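\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage[ruled]{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newcommand{\RePair}{\textnormal{\textsf{RePair}}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dn}{\mathord{\downarrow}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{clm}{Claim}

\begin{document}

\title{Approximation ratio of RePair via recompression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\RePair, also known as byte-pair encoding, builds a grammar for a text of length $N$
by repeatedly replacing a most frequent pair of letters.
Its approximation ratio was known to lie between $\Omega(\log N/\log\log N)$ and $\Oh((N/\log N)^{2/3})$.
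We show that the ratio is neither polylogarithmic nor polynomial:
it is at most $2^{\Oh((\log N)^{2/3}(\log\log N)^{1/3})}$ on every text,
and at least $2^{\Omega(\sqrt{\log N})}$ on an infinite family of texts.
Both bounds hold for every way of breaking ties.

The analysis uses Je\.z's recompression. We follow the run of the algorithm on a small grammar for the input
and keep track of the letters that have to be popped from its nonterminals.
The new ingredient is that the decrease of the largest frequency can serve as credit.
\end{abstract}
\keywords{Grammar-based compression; RePair; byte-pair encoding; approximation ratio; recompression}
\maketitle

\section{Introduction}

\subsection{Grammar based compression and \RePair}
A grammar-based compressor describes a text by a context-free grammar that derives this text and nothing else.
One of the best known compressors of this kind is \RePair, due to Larsson and Moffat~\cite{LM}.
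As long as some pair of adjacent letters is repeated, it replaces a most frequent pair by a fresh letter.
The same rule appears in Gage's byte-pair encoding~\cite{Gage},
which has become a standard way of building vocabularies for language models~\cite{SHB}.

It is natural to ask how far the output of this greedy rule can be from the optimum.
The \emph{approximation ratio} on a text is the size of the returned grammar
divided by the size $g$ of a smallest grammar for this text.

\subsection{Approximation ratio}
Ratio $\Oh(\log N)$, where $N$ is the length of the text,
is achieved by several algorithms designed for this purpose~\cite{Charikar,Jez,Rytter}.
The compressors used in practice were examined by Charikar et al.~\cite{Charikar}.
They proved polynomial lower bounds for LZ78, Bisection and Sequential.
For \RePair{} they obtained a lower bound $\Omega(\sqrt{\log N})$ and an upper bound $\Oh((N/\log N)^{2/3})$,
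and left the gap as an open problem.
Bannai et al.~\cite{Bannai} raised the lower bound to $\Omega(\log N/\log\log N)$, using a binary alphabet.
We know of no further improvement of either bound.

Other guarantees for \RePair{} concern different measures.
Its output can be bounded in terms of empirical entropy~\cite{ON},
which does not capture long repetitions.
The number of letters saved by a given number of replacements is within a constant factor of the optimum~\cite{KV},
but this does not bound the number of letters that remain.

In this paper we show that the worst-case ratio of \RePair{} lies between
\[
2^{\Omega(\sqrt{\log N})}\qquad\text{and}\qquad 2^{\Oh((\log N)^{2/3}(\log\log N)^{1/3})}\enspace ,
\]
see Theorem~\ref{thm:lower} and Theorem~\ref{thm:upper}.
Thus \RePair{} is an $N^{o(1)}$-approximation, unlike the three compressors above,
but it is not a polylogarithmic one.

\subsection{Proposed approach: recompression}
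Our starting point is Je\.z's analysis of his own compressor~\cite{Jez}.
He imagines that each replacement made in the text is also made in a smallest grammar.
An occurrence of a pair may straddle the end of a nonterminal,
and then a letter, or a whole block of equal letters, is first \emph{popped} out of this nonterminal.
The size of the output is bounded by assigning credit to the popped letters.
His algorithm works in $\Oh(\log N)$ phases and needs $\Oh(1)$ pops per nonterminal in each of them.

\RePair{} has no such phases. Every single replacement may force a pop,
and a long sequence of pops can make two occurrences of a nonterminal look different along their whole length.
We do not try to prevent this. We show instead that it is expensive to \emph{repeat}.
If the boundary exposed by a pop is later absorbed in both occurrences, at different times,
then the largest frequency must have decreased.
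So in a period during which the frequency drops by a factor $2^E$,
a nonterminal develops only $\Oh(E^2)$ variants, apart from margins at its ends.
Few variants imply that some pair is frequent, and so the text keeps shrinking quickly.

The lower bound runs this argument backwards.
We force $r$ long sequences of pops, which split a string into $2^r$ variants.
Each sequence costs a factor $2^{\Oh(r)}$ in frequency, so the text has length $2^{\Oh(r^2)}$.

\subsection{Strengths and limits of the results}
The upper bound needs no assumption on the text, the alphabet or the treatment of ties.
The lower bound does not rely on unlucky ties either.
On the other hand, we do not determine the exact order of growth:
the exponents $1/2$ and $2/3$ of $\log N$ do not match.
Also, the alphabet of our hard texts grows with $N$.

\subsubsection*{Comparison with earlier work}
Sakai et al.~\cite{Sakai} used recompression to run \RePair{} directly on a compressed input;
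their concern is the time and space of the computation.
The locality property in Lemma~\ref{lem:local} is known, see Berglund and van der Merwe~\cite{BM}.
The only external result used in our proofs is the balancing of grammars due to Rytter~\cite{Rytter}.

\subsubsection*{Note on the definition}
The papers~\cite{Charikar,Bannai} use a variant of \RePair{} that may replace a longer string at once.
Our bounds hold for this variant too, see Section~\ref{sec:variant}.

\section{The algorithm}
The input is a text $T$ of length $N\ge 4$.
The size of a grammar is the total length of its right-hand sides, and logarithms are binary.
The symbols introduced by \RePair{} are called letters, like the original ones.
The \emph{frequency} of a pair is the largest number of its disjoint occurrences.

\begin{algorithm}[H]
\caption{\RePair}
\begin{algorithmic}[1]
\State $T_0\gets T$
\For{$\tau\gets 1,2,\ldots$}
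  \State $f_\tau\gets$ the largest frequency of a pair in $T_{\tau-1}$
  \If{$f_\tau<2$}
    \State \Return the rules made so far and a start rule with body $T_{\tau-1}$
  \EndIf
  \State choose a pair $a_\tau b_\tau$ of frequency $f_\tau$ and make a rule $c_\tau\to a_\tau b_\tau$
     \Comment{$c_\tau$ is fresh}
  \State obtain $T_\tau$ from $T_{\tau-1}$ by replacing $a_\tau b_\tau$ with $c_\tau$, from left to right
\EndFor
\end{algorithmic}
\end{algorithm}

Iteration $\tau$ is called \emph{step} $\tau$, and \emph{time} $\tau$ is the moment after it.
It is a \emph{square step} if $a_\tau=b_\tau$.
Old pairs gain no occurrences and $c_\tau$ occurs $f_\tau$ times, so $f_1\ge f_2\ge\cdots$.
For a letter $c$, let $c\dn s$ be the string obtained from $c$ by undoing all steps later than $s$.

The \emph{cuts} of $T$ are the places $0,\ldots,N$ between and around its letters.
Each occurrence of a letter in $T_\tau$ derives an interval of $T$.
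This interval, labelled with the letter, is a \emph{token}.
A cut is \emph{open} as long as it is an end of a token.
Step $\tau$ \emph{closes} exactly $f_\tau$ cuts, and at any time $s<\tau$
each of them is preceded by $a_\tau\dn s$ and followed by $b_\tau\dn s$.

\begin{lemma}\label{lem:local}
Suppose that two intervals of $T$ spell the same string and that their ends are open at time $\tau$.
Then they consist of the same tokens at time $\tau$ and at all earlier times.
\end{lemma}
\begin{proof}
We use induction on time. No replaced occurrence straddles an end of the intervals.
A step that is not a square step replaces all occurrences inside them.
In a square step for $aa$, the number of letters $a$ directly preceding an interval that begins with $a$ is even,
because its left end stays open. So the interval is treated as if the text began there.
\end{proof}

\subsection{Blocks}
A \emph{block} is a nonempty sequence of equal letters, or of consecutive tokens with equal labels.
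Later steps cannot make a block complicated.

\begin{lemma}\label{lem:block}
If an interval is a block at some time, then at each later time it contains at most $\log N+3$
open cuts that separate different letters.
\end{lemma}
\begin{proof}
View the tokens lying within the interval as a main block followed by some spare tokens, initially none.
A square step for the letter of the main block turns it into a block of at most half the length
and adds at most one spare token. This happens at most $\log N+1$ times.
Other steps can shorten the main block but do not increase the number of spare tokens.
Every cut in question is the left end of the main block, the left end of a spare token, or the last open cut of the interval.
\end{proof}

\subsection{Epochs}
The steps with $2^j\le f_\tau<2^{j+1}$ form the $j$-th \emph{epoch}.
Within an epoch there is little freedom in how a cut gets closed.

\begin{lemma}\label{lem:epoch}
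Consider the steps of one epoch, starting with step $s+1$.
\begin{enumerate}[(i)]
\item No letter created in the epoch is used twice in the derivation of another such letter.
\item If a step of the epoch replaces $AA$, then $A$ is a letter of $T_s$,
and no earlier step of the epoch closes a cut lying between two letters $A$ of $T_s$.
\item Take two occurrences of a string $u$ in $T_s$, and a cut $x$ between two letters of $u$
that is not inside the first or the last maximal block of $u$.
Suppose that $x$ is closed by step $t$ in one occurrence and by step $t'>t$ in the other, both in the epoch.
Then $x$ lies between two equal letters $A$ of $u$, and step $t$ replaces $AA$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each letter of the $j$-th epoch is created in at least $2^j$ places,
while every pair has frequency below $2^{j+1}$ in $T_s$.
So for different letters $c,c'$ of the epoch:
\begin{itemize}
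\item $c\dn s$ does not contain two disjoint occurrences of one pair;
\item if $c\dn s$ and $c'\dn s$ contain the same pair, then one of $c,c'$ is used in the derivation of the other,
as otherwise all their tokens are disjoint.
\end{itemize}
The first statement gives (i). Then (i) and the second statement give (ii).

In (iii), the second statement shows that $c_t$ is used in the derivation of $c_{t'}$.
So the pair around $x$ occurs twice in $c_{t'}\dn s$: at the cut closed by step $t'$ and at the one closed by step $t$.
These occurrences must overlap. Hence the pair is $AA$ and the two cuts are neighbours in one block of $A$'s.
Step $t$ therefore closes $x$ in the first occurrence of $u$ and a neighbour of $x$ in the second.
If $c_t\dn s$ contained a letter other than $A$,
it would determine the distance from the closed cut to a particular end of the maximal block of $A$'s.
This block has the same ends in both occurrences, a contradiction.
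So $c_t\dn s$ is a power of $A$. It is $AA$, since otherwise $c_{t'}\dn s$ would contain $A^4$.
\end{proof}

\subsection{Maximal strings}\label{sec:variant}
The variant in~\cite{Charikar,Bannai} counts disjoint occurrences in all right-hand sides.
It replaces a longest string $u$ among the most frequent strings of length at least two.
This is a run of \RePair{} with a particular choice of ties (compare~\cite{Furuya}).

Indeed, let $f$ be the frequency of $u$, which is also the largest frequency of a pair.
If $u$ contains a pair of different letters, all $f$ occurrences of this pair lie in the replaced occurrences of $u$.
We replace this pair and then absorb the other letters of $u$ one by one, always at frequency $f$.
Otherwise $u=aa$ or $u=aaa$. In the latter case all maximal blocks of $a$ have length $1$ or $3$, and two steps suffice.
In every case no pair of $u$ is left in the text and none has two disjoint occurrences in $u$,
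so the new rule plays no part in later rounds.
The sizes of the two grammars differ by a factor of at most $2$.

\section{Size of the grammar: recompression}
Let $\Lambda=(\log N)^{2/3}(\log\log N)^{1/3}$. In this section we prove the following.

\begin{theorem}\label{thm:upper}
For every text and every way of breaking ties, \RePair{} returns a grammar of size at most $g\cdot 2^{\Oh(\Lambda)}$.
\end{theorem}

By~\cite{Rytter}, the text has a grammar $G$ in Chomsky normal form with $\Oh(g\log N)$ nonterminals,
whose derivation tree has height $d=\Oh(\log N)$.
A \emph{copy} of a nonterminal $X$ of $G$ is an interval of $T$ derived from a node labelled with $X$.
We number the cuts of a copy from its left end, so that one number names a cut in every copy of $X$.
Such a cut may be open in some copies and closed in others.

Two copies \emph{agree} on $[p,q]$ at a given time if some cuts $x\le p$ and $y\ge q$ of $X$ are open in both.
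By Lemma~\ref{lem:local} they then have the same tokens between $x$ and $y$,
in particular the same last open cut $\le p$ and the same first open cut $\ge q$.
So agreement is transitive and divides the copies into classes;
a copy that agrees with no other forms its own class.

Fix a time $t^*$, at which we shall look for a frequent pair.
Fix also a set of \emph{marked} cuts of $T$, each of which separates two different letters of $T_{t^*}$.
Steps after $t^*$ are ignored.
For an integer parameter $E\ge1$, a \emph{period} consists of the steps of $E$ consecutive epochs.

\subsection{Intuition}
Two copies start with the same tokens, and differences enter at their ends.
Suppose that the common part begins with $BC$ and that $B$ is joined to its left neighbour in one copy only.
Then $B$ is popped from the common part, which now begins at the cut between $B$ and $C$.
Next this cut is closed in one copy, and $C$ is popped.
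If the other copy closes the same cut later, then two different steps have used up occurrences of $BC$.
All these occurrences were present when $B$ was popped,
so the largest frequency has dropped between the two pops.
In one period this can be paid for only a limited number of times.
All other such cuts stay open, and no further difference can pass them.

The argument fails when $B=C$, as occurrences of $BB$ may overlap.
As in~\cite{Jez}, blocks need a separate treatment, which is given in Section~\ref{sec:blocks}.

\subsection{Popping letters}
Fix a period with steps $s+1,\ldots,s'$, a nonterminal $X$ and its cuts $p_0<p_1<p_2<p_3$.
A set $\F$ of copies of $X$ is a \emph{left family} if
\begin{enumerate}[(F1)]
\item at time $s$ some cut of $[p_0,p_1]$ is open in all of them;
\item at time $s'$ no cut of $[p_0,p_1]$ is open in two of them;
\item whenever a cut $x\in[p_0,p_1]$ is open in two of them, at a time between $s$ and $s'$,
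these two have the same tokens from $x$ up to some cut $\ge p_2$.
\end{enumerate}
Informally, these copies get separated by differences coming from the left.
A \emph{right family} is the mirror notion, with $[p_2,p_3]$ in place of $[p_0,p_1]$.
The arguments about left families use the direction of scanning only through Lemmas~\ref{lem:local}--\ref{lem:epoch},
whose statements are symmetric. So they apply to right families as well.

The \emph{front} of two copies in $\F$ is the smallest cut of $[p_0,p_1]$ open in both.
It moves to the right and disappears by time $s'$.
When step $\tau$ moves the front, it \emph{pops} the tokens of $T_{\tau-1}$ between the old front and the new one.
When the front disappears, the popped tokens are those starting between the old front and $p_1$, inclusive.

The tokens popped by one step form a block.
Indeed, a step that is not a square step joins the first common token to its left neighbour
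and leaves the next cut open in both copies.
A square step leaves open the far end of the maximal block containing this token.

A \emph{stop} is a cut to which the front moves.
Let the front reach a stop $x$ in step $\tau$ and leave it in step $t$.
Let $B$ and $C$ be the letters popped by these two steps, and let $u=C\dn(\tau-1)$.
So at time $\tau-1$ the cut $x$ is preceded by $B$ and followed by $u$, in both copies.
The stop is \emph{plain} if $u$ is not a power of $B$.
A plain stop is \emph{paid} if there is a step $t'$ with $t<t'\le s'$ such that
$a_{t'}\dn(\tau-1)$ ends with $B$ and $b_{t'}\dn(\tau-1)$ begins with $u$.

\begin{lemma}\label{lem:credit}
The front of two copies has fewer than $2^E$ paid stops.
\end{lemma}
\begin{proof}
Consider a paid stop. The cuts closed by steps $t$ and $t'$ give $f_t+f_{t'}$ different occurrences of $Bu$ in $T_{\tau-1}$.
The string $Bu$ contains a pair of different letters, and occurrences of such a pair are disjoint. Hence
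\[
f_\tau\ge f_t+f_{t'}\ge f_t+f_{s'}\enspace .
\]
The step that leaves a stop is the one that reaches the next stop, so these decreases add up.
Their sum is less than $f_{s+1}<2^Ef_{s'}$.
\end{proof}

\begin{lemma}\label{lem:nonplain}
Suppose that the front of two copies passes over an interval and has no plain stop in its interior.
Then this interval contains at most $\log N+3$ marked cuts of either copy.
\end{lemma}
\begin{proof}
Let the interval be covered by the tokens popped in successive moves $\tau_1<\cdots<\tau_k$ of the front,
with all intermediate stops in its interior. Let $B_i$ be the letter popped in step $\tau_i$.
By assumption $B_{i+1}\dn(\tau_i-1)$ is a power of $B_i$.
So at time $\tau_1-1$ the interval lay within a block of $B_1$'s, and Lemma~\ref{lem:block} applies.
\end{proof}

A cut is \emph{exceptional} if, for some two copies in $\F$,
it is a paid stop or it is their front at the end of an epoch.
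There are at most $|\F|^2(2^E+E)$ exceptional cuts.

\begin{lemma}\label{lem:lock}
Let $x$ be a plain stop of two copies that is not exceptional.
Suppose that the step in which their front leaves $x$ closes $x$ in only one of them.
Then at the end of the epoch of this step, $x$ is open in the other one and closed in all remaining copies of $\F$.
\end{lemma}
\begin{proof}
Let $\pi$ be the copy in which $x$ stays open, and use the notation above.
A step $t'>t$ of the period that closed $x$ in $\pi$ would make $x$ a paid stop. So $x$ is open in $\pi$ at time $s'$.

Suppose that at the end of the epoch $x$ is also open in a copy $\pi'$.
As $x$ is not exceptional, the front of $\pi$ and $\pi'$ is then smaller than $x$.
By (F3) and Lemma~\ref{lem:local} these copies have had the same tokens on both sides of $x$ up to this time.
So a later step of the period that closed $x$ in $\pi'$ would also make $x$ paid.
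Thus $x$ is open in both copies at time $s'$, contrary to (F2).
\end{proof}

\subsection{Dealing with blocks}\label{sec:blocks}
Consider one epoch of the period, a set $\G\subseteq\F$, and a cut $y\in[p_0,p_1]$
that is open in all copies of $\G$ when the epoch begins.
At that time these copies have the same tokens from $y$ to beyond $p_1$.
A cut of $(y,p_1]$ that separates two different letters at that time is a \emph{border}.
Let $y'$ and $y''$ be the first and the last border; if there are none, $[y',y'']$ is taken to be empty.
For $x\in[y',y'']$ let $x^-$ be the last border that is at most $x$.

A cut $z\in[y',y'']$ is \emph{private} to a copy of $\G$ if $z^-$ is not exceptional
and, at the end of the epoch, $z$ is open in this copy and in no other copy of $\G$.

\begin{lemma}\label{lem:four}
At most four copies of $\G$ have private cuts.
\end{lemma}
\begin{proof}
All steps in this proof belong to the epoch, and all copies to $\G$.
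We first note two facts about cuts $x\in[y',y'']$.
\begin{enumerate}[(A)]
\item If two different steps close $x$, in two copies, then the earlier one is a square step.
A square step closes no border, so a border is closed by at most one step.
\item If a square step closes $x$ in one copy but not in another,
then an earlier step has closed $x^-$ in exactly one of them.
\end{enumerate}
Fact (A) follows from Lemma~\ref{lem:epoch}.
For (B), take the maximal block that contained $x$ when the epoch began.
By Lemma~\ref{lem:epoch}(ii), just before the square step all its inner cuts are still open in both copies.
By (F3) the copies have the same tokens from its first inner cut on.
If $x^-$ is open in both or closed in both, then $x$ lies in the same maximal block in both copies,
and the step treats it alike. This proves (B).

Suppose now that five copies have private cuts $z_1,\ldots,z_5$.
Let $r_i\le z_i$ be the first cut $\ge y'$ that is open in copy $i$ at the end of the epoch. By (F3),
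\begin{equation}\label{eq:star}
\text{at the end of the epoch, copies $i\ne j$ have no common open cut in $[y',z_i]$.}
\end{equation}
So the $r_i$ are distinct, and we number the copies so that $r_1<\cdots<r_5$.
Let $z=\min(z_3,r_4)$. As $z<r_5$, every cut of $[y',z]$ is closed in copy $5$ by the end of the epoch.

\begin{clm}\label{clm:chain}
Let $i\in\{3,4\}$. Throughout the epoch:
\begin{enumerate}[(a)]
\item every cut of $[y',z]$ that is open in copy $5$ is open in copy $i$;
\item if a step closes $x\in[y',z]$ in copy $5$ but not in copy $i$,
then the token it creates there starts before $y'$, and $x$ is not a border.
\end{enumerate}
\end{clm}
\begin{proof}
We first show that (b) holds for any step after which (a) holds.
The left end of the created token is open in copy $5$.
If it were at least $y'$, it would be open in copy $i$, and by (F3) the cut $x$ would be closed in both.
So the token starts before $y'$.
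If $x$ is a border, then by (A) it stays open in copy $i$, so $x\ge r_i>r_1$.
The token covers $r_1$, hence this step does not close $x$ in copy $1$, and by (A) no other step does.
Then $x$ stays open in copies $1$ and $i$, contrary to~\eqref{eq:star}.

Statement (a) holds when the epoch begins. Suppose that it first fails after step $\tau$, at a cut $x$.
Then step $\tau$ closes $x$ in copy $i$ and a later step closes it in copy $5$.
By (A), $\tau$ is a square step.
By (B), an earlier step closed the border $x^-$ in exactly one of the two copies, and by (a) this was copy $5$.
This contradicts (b) for that earlier step.
\end{proof}

Suppose first that $z=r_4$, and consider the step that closes $r_4$ in copy $5$.
By (b) with $i=4$, its token covers $r_1,\ldots,r_4$.
So it is not a square step, and it does not close $r_4$ in copy $3$.
By (a) the cut $r_4$ was open in copy $3$ before this step, and by (A) no later step closes it.
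Thus $r_4$ stays open in copies $3$ and $4$, contrary to~\eqref{eq:star}.

Hence $z=z_3$. By (b), the step that closes $z_3$ in copy $5$ creates a token covering $r_1$, $r_2$ and $z_3$.
It is not a square step, and it does not close $z_3$ in copies $1$ and $2$.
But $z_3$ is private to copy $3$, so by (A) a square step closes it in copies $1$ and $2$.
Let $x=z_3^-$, and let $t$ be the step that closes $x$ in copy $5$.
By (A) no other step closes $x$, and by (b) step $t$ closes it in copy $3$.
Now (B) shows that $x$ stays open in both copies $1$ and $2$.

Just before step $t$, the cut $x$ was the front of copies $1$ and $3$.
Otherwise they would have the same letters around $x$, and step $t$, which is not a square step, would close $x$ in both.
This front was at most $y$ when the epoch began, so $x$ is a stop reached during the epoch.
If it were not plain, then just before it was reached it would have the same letter $B$ on both sides.
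As $x$ is a border, $B$ would be a letter created in the epoch, used twice in the derivation of $c_t$,
contrary to Lemma~\ref{lem:epoch}(i).
So $x$ is plain, and it is not exceptional because $z_3$ is private.
By Lemma~\ref{lem:lock} it is closed in copy $2$ by the end of the epoch, a contradiction.
\end{proof}

\subsection{Counting the variants of a nonterminal}
Let
\[
Y=(4E+2)^2(2^E+E),\qquad M=\lceil E(2Y+5)(\log N+3)\rceil+1\enspace ,
\]
so that $M=2^{\Oh(E)}\log N$.

\begin{lemma}\label{lem:family}
If each copy in a left family has at least $M$ marked cuts in $[p_0,p_1]$, then the family has at most $4E+1$ members.
The same holds for right families and $[p_2,p_3]$.
\end{lemma}
\begin{proof}
Suppose that $\F$ is such a family with exactly $4E+2$ members. It has at most $Y$ exceptional cuts.
Start with $\G=\F$, and let $y$ be the first cut of $[p_0,p_1]$ open in all copies at time $s$.
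In each epoch remove from $\G$ the copies that have private cuts.
Then advance $y$ to the first cut of $[y,p_1]$ that is open in all remaining copies at the end of the epoch.
If there is none, advance it to $p_1+1$ and stop.
By Lemma~\ref{lem:four} at least two copies always remain, so by (F2) we stop within the period.

Fix a copy $\pi$ that is never removed. We bound the number of its marked cuts that $y$ passes in one epoch.
Let $v$ and $v'$ be the first and the last of them.
At the end of the epoch $v'$ is closed in some remaining copy $\pi'$.
So by (F3) the front of $\pi$ and $\pi'$ passes over $[v,v']$ during this epoch.

Let $x\in(v,v']$ be a plain stop of this front.
The step that leaves $x$ closes it in only one of the two copies.
Otherwise the tokens ending at $x$ would have the same letter in both,
and their left end, which is at least $v$, would be a common open cut smaller than the front.
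By Lemma~\ref{lem:lock}, either $x$ is exceptional or it ends the epoch open in just one copy, which is $\pi$ or $\pi'$.
Neither of them has a private cut. So $x$ or $x^-$ is exceptional, or $x\notin[y',y'']$.

Consequently, all these plain stops lie in at most $Y+2$ intervals that were blocks in $\pi$ when the epoch began:
one for each exceptional cut, the one beginning at $y$, and the one beginning at $y''$.
The rest of $[v,v']$ consists of at most $Y+3$ intervals with no plain stop in their interiors.
By Lemmas~\ref{lem:block} and~\ref{lem:nonplain}, $y$ passes at most $(2Y+5)(\log N+3)$ marked cuts of $\pi$ in the epoch.

Over all epochs this gives fewer than $M$ marked cuts of $\pi$ between the initial $y$ and $p_1$.
This is the desired contradiction, provided that no marked cut of $[p_0,p_1]$ precedes the initial $y$.
We therefore read the lemma with the following convention, which holds in its only application:
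\emph{the copies agree on $[p_0,p_3]$ at time $s$}.
Then the initial $y$ is the first open cut of $[p_0,p_1]$ in every copy.
\end{proof}

\begin{lemma}\label{lem:variants}
Suppose that some copies of $X$ agree on $[p_0,p_3]$ when a period begins,
and that each has at least $M$ marked cuts in $[p_0,p_1]$ and at least $M$ in $[p_2,p_3]$.
Then at the end of the period they fall into at most $(4E+1)^2$ classes of agreement on $[p_1,p_2]$.
\end{lemma}
\begin{proof}
Choose one copy from each class.
For two chosen copies, consider the first time at which they do not agree on $[p_1,p_2]$.
Call them a \emph{left pair} if they then have no common open cut $\le p_1$.
Otherwise they have no common open cut $\ge p_2$, and we call them a \emph{right pair}.

A set in which all pairs are left is a left family.
Conditions (F1) and (F2) are immediate.
For (F3), a left pair with a common open cut in $[p_0,p_1]$ still agrees on $[p_1,p_2]$, and Lemma~\ref{lem:local} applies.
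Likewise, a set in which all pairs are right is a right family.
By Lemma~\ref{lem:family} such sets have at most $4E+1$ members.

Every set $S$ of two or more chosen copies splits into at least two parts so that all pairs from different parts are of one kind.
To see this, take the first step after which not all copies of $S$ agree.
Suppose that a cut $x\le p_1$ is open in two of them after this step.
Before it they had the same tokens from $x$ to a cut $\ge p_2$,
so the left-to-right scan treats all cuts of $[x,p_1]$ alike, and they have the same last open cut $\le p_1$.
Thus having a common open cut $\le p_1$ is transitive on $S$.
If this relation has several classes, they are the parts, and the pairs between them are left.
Otherwise the classes of agreement are the parts, and the pairs between them are right.

It follows by induction that $|S|\le\ell(S)\,r(S)$,
where $\ell(S)$ and $r(S)$ are the largest sizes of subsets with only left and only right pairs.
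Indeed, over the parts one of these two numbers adds up and the other is the maximum.
\end{proof}

\subsection{Finding a frequent pair}
Each period costs a margin on both sides.
To apply Lemma~\ref{lem:variants} to all periods in turn,
we need many copies of one nonterminal in which the margins are at the same places.

\begin{lemma}\label{lem:frequent}
If $|T_{t^*}|\ge2$, then some pair has frequency at least $|T_{t^*}|/(g\cdot2^{\Oh(\Lambda)})$ in $T_{t^*}$.
\end{lemma}
\begin{proof}
Set
\[
E=\lceil\Lambda\rceil,\qquad P=\lceil(\log N)/E\rceil,\qquad
\Delta=\lceil(\log N)^{1/3}(\log\log N)^{2/3}\rceil\enspace .
\]
The steps up to $t^*$ form at most $P$ periods.
Each of $\log M$, $P\Delta$, $(d/\Delta)\log(4P)$ and $P\log(4E+1)$ is $\Oh(\Lambda)$.

For some power of two $m$, the number $\beta$ of maximal blocks of $T_{t^*}$ with length in $[m,2m)$
satisfies $2m\beta(\log N+1)\ge|T_{t^*}|$. Mark the left ends of these blocks, except cut $0$.
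It is enough to find a pair of frequency $m\beta/(g\cdot2^{\Oh(\Lambda)})$.
Some pair has frequency at least $m/2$, so we are done whenever $\beta=2^{\Oh(\Lambda)}$.

Call a node of the derivation tree \emph{heavy} if at least $M$ marked cuts lie strictly inside its interval.
We may assume that the root is heavy.
Every marked cut separates the children of a heavy node or lies inside a child of a heavy node that is not heavy itself.
So if $\lambda_j$ is the number of heavy nodes at depth $j$,
then $\lambda_{j^*}\ge(\beta-1)/(2M(d+1))$ for some $j^*$.

Go up from depth $j^*$ in jumps of $\Delta$.
If the number of heavy nodes never drops by a factor greater than $4P$,
then $\lambda_{j^*}\le2^\Delta(4P)^{d/\Delta}$, and so $\beta=2^{\Oh(\Lambda)}$.
Otherwise the first such drop gives a depth $j$ with
\[
\lambda_{j+\Delta}>4P\lambda_j\qquad\text{and}\qquad\lambda_{j+\Delta}\ge\lambda_{j^*}/(4P)^{d/\Delta}\enspace .
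\]
Call a node at depth $j$ \emph{rich} if it has at least $2P+1$ heavy descendants at depth $j+\Delta$.
Ancestors of heavy nodes are heavy, so the other nodes account for less than half of $\lambda_{j+\Delta}$.
Hence there are at least $\lambda_{j+\Delta}/2^{\Delta+1}$ rich nodes.

For each rich node record its nonterminal and the paths to $2P+1$ of these descendants.
There are $\Oh(g\log N)\cdot2^{\Delta(2P+1)}$ possible records.
So $\beta/(g\cdot2^{\Oh(\Lambda)})$ rich nodes have the same record.
They give disjoint copies of one nonterminal, with the same subintervals $I_1,\ldots,I_{2P+1}$, listed from left to right.
In every copy, each of these subintervals has at least $M$ marked cuts strictly inside.

For $0\le i\le P$ let $J_i$ extend from the left end of $I_{i+1}$ to the right end of $I_{2P+1-i}$.
At time $0$ all the copies agree on $J_0$.
In the $i$-th period apply Lemma~\ref{lem:variants} with $[p_0,p_3]=J_{i-1}$ and $[p_1,p_2]=J_i$, and keep the largest class.
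In total we lose a factor of at most $(4E+1)^{2P}=2^{\Oh(\Lambda)}$.

The $k\ge\beta/(g\cdot2^{\Oh(\Lambda)})$ remaining copies agree on $J_P=I_{P+1}$ at time $t^*$; as before, we may assume $k\ge2$.
This interval contains two marked cuts of the first copy.
So the common tokens include a block of length at least $m$ and the letter before it.
Hence some pair has frequency at least $km/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $D=g\cdot2^{\Oh(\Lambda)}$ be the denominator in Lemma~\ref{lem:frequent}.
Each step removes at least a $1/D$ fraction of the letters, so there are at most $D\ln N$ steps.
In the final text all frequencies are at most $1$, so its length is at most $D$.
The returned grammar has size at most $D(2\ln N+1)$.
\end{proof}

\section{A hard text and its analysis}
Lemma~\ref{lem:credit} says that repeating a long sequence of pops costs frequency.
We now build a text that pays this cost.

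\begin{theorem}\label{thm:lower}
For every $r\ge3$ there is a text of length $N\le2^{7r(r+1)}$ with $g=\Oh(r^3\,8^r)$
on which \RePair{} returns a grammar of size at least $16^r/2$, for every way of breaking ties.
The approximation ratio on these texts is $2^{\Omega(\sqrt{\log N})}$.
\end{theorem}

Let $W=2^r$. For $\alpha,\beta\in\{1,\ldots,W\}$ define a string $w_{\alpha\beta}$ of length $W^2-1$ by
\[
w_{\alpha\beta}[p]=
\begin{cases}
x_p&\text{if $W$ does not divide $p$,}\\
x_{p,\alpha}&\text{if $p$ is an odd multiple of $W$,}\\
x_{p,\beta}&\text{if $p$ is an even multiple of $W$,}
\end{cases}
\]
where letters with different indices are different.
For $0\le j\le r$, a \emph{$j$-word} is a substring of length $2^j$ of one of these strings.
It determines its starting position and covers at most one multiple of $W$,
so there are at most $W^3$ different $j$-words.
For $j\ge1$ the two halves of a $j$-word are $(j-1)$-words.

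Let $Q=W^7$ and $F(j,p)=(W^2-p)\,Q^{r+1-j}$.
The text is the concatenation of the following strings, each followed by a letter that occurs nowhere else.
\begin{description}
\item[payload] The suffixes of each $w_{\alpha\beta}$ that start at positions $1,\ldots,W$. There are $W^3$ of them.
\item[gadgets] For $1\le j\le r$ and each $j$-word $v$ starting at position $p$,
the string $v(\#_v\,v)^{F(j,p)-1}$, where the letter $\#_v$ is used only in this gadget.
\end{description}
Let $L_j$ be the total length of the payload and of the gadgets of all $j'$-words with $j'>j$, including separators.
The payload contributes at most $W^5$, and each $j'$ contributes at most $2W^6Q^{r+1-j'}$. Hence
\begin{equation}\label{eq:background}
L_j\le4W^6Q^{r-j}<Q^{r+1-j}\enspace .
\end{equation}
In particular $N=L_0<Q^{r+1}=2^{7r(r+1)}$.

\begin{lemma}\label{lem:small}
The text has a grammar of size $\Oh(r^3W^3)$.
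\end{lemma}
\begin{proof}
Define each $j$-word from its halves, at total cost $\Oh(rW^3)$.
Each of the at most $rW^3$ gadgets then costs $\Oh(\log N)=\Oh(r^2)$, by repeated squaring.
The suffix of $w_{\alpha\beta}$ starting at position $W$ is a concatenation of $W-1$ many $r$-words,
so all these suffixes cost $\Oh(W^3)$.
Every payload string is one of them preceded by a suffix of $x_1\cdots x_{W-1}$, and the latter suffixes cost $\Oh(W)$ together.
The start rule has length $\Oh(rW^3)$.
\end{proof}

A word $v$ is \emph{finished} once the pair formed by the letters for its halves has been replaced.
From then on every pair inside its gadget derives a string containing $\#_v$, so it occurs nowhere else.
Steps replacing such pairs do not affect the rest of the text, and we call them \emph{idle}.

\begin{lemma}\label{lem:order}
Apart from idle steps, \RePair{} begins with $r$ rounds.
Round $j$ finishes all $j$-words, in nondecreasing order of their starting positions.
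\end{lemma}
\begin{proof}
We use induction on the steps.
Because of the order of positions, round $j$ pairs up the letters for $(j-1)$-words from left to right.
It does so in every payload string and in every occurrence of $v$ in the gadget of an unfinished word $v$.
At most one of these letters is left over, at the end of a payload string, and later rounds do not touch it.

Suppose that we are in round $j$ and that $p$ is the smallest starting position of an unfinished $j$-word.
In the gadget of an unfinished $j$-word, each occurrence of this word consists of the two letters for its halves.
If the word starts at $p$, this pair has frequency at least $F(j,p)$.

Consider any other pair whose replacement would not be idle.
If it contains a separator of the text or a letter $\#_v$, its frequency is at most $\max(F(j,p)-1,L_j)$.
Otherwise it occurs in the gadget of at most one $j$-word, which starts after $p$, and at most $L_j$ times elsewhere.
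Its frequency is then at most $F(j,p+1)+L_j$.
By~\eqref{eq:background} both bounds are smaller than $F(j,p)$.
So the next step that is not idle finishes a $j$-word starting at $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
After round $r$, each payload string begins with $W-1$ letters that stand for $r$-words.
Two consecutive ones cover an odd and an even multiple of $W$, so they determine $\alpha$ and $\beta$.
They also determine their position, whose residue modulo $W$ identifies the suffix of $w_{\alpha\beta}$.
No gadget contains such a pair.

Hence $W^3(W-2)$ pairs occur exactly once in the current text.
The cuts inside them are never closed,
since a step closes at least two cuts and these have the same neighbouring letters at every earlier time.
The final text therefore has at least $W^3(W-2)\ge16^r/2$ letters.
By Lemma~\ref{lem:small} the ratio is $\Omega(2^r/r^3)$, and $r\ge\sqrt{(\log N)/7}-1$.
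\end{proof}

\end{document}
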